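# Planar first-passage percolation is noise sensitive

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benjamini asked in 2011 whether the event that the first-passage time from $(0,0)$ to $(n,0)$ exceeds its median is noise sensitive. We prove that it is. The result holds in every direction, for every threshold and for a general class of bounded weights, with no assumption on the limit shape. The proof also shows that the variance of the passage time grows faster than $\log n$, and that the variance of the crossing time of a square diverges.

## 1. Introduction

Give the edges of $\mathbb Z^2$ independent weights $\omega_e$ with law $G$. Let $T_v$ be the minimal weight of a path from $0$ to $v$. Let $T_v^\varepsilon$ be the same quantity after each weight is resampled independently with probability $\varepsilon$. Throughout we assume
$$a:=\min\operatorname{supp}G>0,\qquad b:=\max\operatorname{supp}G<\infty,\qquad G(\{a\})<\vec p_c ,$$
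where $\vec p_c>1/2$ is the critical probability of oriented bond percolation. This covers Benjamini's case, the uniform law on $\{a,b\}$, and every non-atomic law with compact support in $(0,\infty)$.

**Theorem 1.** Fix $\varepsilon\in(0,1]$ and $\Theta>0$. As $|v|\to\infty$:

1. $\displaystyle\sup_{m,m'}\big|\mathbb P(T_v>m,\ T_v^\varepsilon>m')-\mathbb P(T_v>m)\,\mathbb P(T_v>m')\big|\to0$.
2. $\operatorname{Corr}(T_v,T_v^\varepsilon)\to0$.
3. $\displaystyle\sup_m\mathbb P\big(|T_v-m|\le\Theta\sqrt{\log|v|}\big)\to0$. In particular, $\operatorname{Var}(T_v)/\log|v|\to\infty$.

Part 1 answers Benjamini's question, as recorded in [1]. By part 3, the probability of exceeding the median tends to $1/2$, so the event is non-degenerate.

Let $t(n,k)$ be the minimal weight of a left-right crossing inside $[0,n]\times[0,k-1]$.

**Theorem 2.** We have $\inf_{n\ge k}\frac kn\operatorname{Var}t(n,k)\to\infty$ as $k\to\infty$. In particular, $\operatorname{Var}t(n,n)\to\infty$.

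Both theorems are qualitative: the proofs give no useful rate.

### Previous results

Ahlberg and de la Riva [1] proved noise sensitivity for a different observable, the best crossing of an $n\times n$ square among paths of vertical extent at most $n^\alpha$, with $\alpha<1/22$. Dembin and Elboim [2] reached $\alpha<1/2$, and treated the unrestricted square under an unproved curvature assumption. Ahlberg, Hillairet and Toropova [3] proved decorrelation for geometric last-passage percolation, which is exactly solvable. To my knowledge, parts 1 and 2 were not known for any first-passage weight law.

For the laws considered here, the best variance lower bound in a prescribed direction was the $c\log|v|$ of Newman and Piza [4]. Their polynomial bound requires a direction of curvature. Fluctuations of order at least $\sqrt{\log|v|}$ were proved in [5, 6, 7]. Elboim [8] bounded the probability of a unit interval by $C/\sqrt{\log|v|}$ for absolutely continuous laws. For discrete laws, even its convergence to zero is listed as open in [1].

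For rectangles, the known unconditional bound was $\operatorname{Var}t(n,k)\ge cn/k$, and [1, §7] points out the need to improve it. Divergence of $\operatorname{Var}t(n,n)$ was known under curvature assumptions [2, 9]. A recent preprint [10] proves strict convexity of the limit shape for exponential weights. It does not cover our laws and is not used here.

### Idea of the proof

Noise sensitivity essentially says that $\sum_z\mathbb P(z\in\text{geodesic})^2$ is negligible compared with the variance. We compare the two without estimating either.

Suppose they are comparable. Then the point where the geodesic crosses a column is only weakly correlated with the weights on either side. This forces a weak form of additivity: if resampling the slab on the left lowers $T$, and so does resampling the slab on the right, then resampling both lowers $T$.

An entropy inequality, iterated over scales, then shows that a slab of width $r$ creates fluctuations of size at least $s=r^{0.4}$. Passage times are Lipschitz in their endpoints, so geodesics within distance $s$ of each other share these fluctuations. The variance therefore exceeds the sum above by a factor of order $s^3/r=r^{0.2}$, a contradiction.

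### Conventions

Constants $c,C>0$ depend only on $G$ unless indicated. We write $|z|$ for the sup norm and $B_r(z)=\{y:|y-z|\le r\}$. The edges of a vertex set $B$ are those with both endpoints in $B$, and $\omega_B$ denotes their weights. A path is *monotone* if its length equals the $\ell^1$ distance between its endpoints.

We use the Harris and BK inequalities and the orthogonal Hoeffding decomposition $F=\sum_SF_S$, for which $\mathbb E[F\mid\omega_{S'}]=\sum_{S\subset S'}F_S$. We also use two published results.

* For $p<\vec p_c$, the probability of an open oriented path of length $k$ from $0$ decays exponentially in $k$ [11].
* On a product of copies of a finite probability space, a function $g$ of Hoeffding degree at most $k$ satisfies $\|g\|_4\le C'\|g\|_2$. Here $C'$ depends only on $k$ and that finite space [12, Chapter 10].

## 2. Setting and local modifications

Let $D$ be $\mathbb Z^2$ or a lattice rectangle, and let $A_+,A_-\subset D$ be finite and nonempty. Let $T$ be the minimal weight of a path in $D$ from $A_+$ to $A_-$. Let $\gamma$ be the first minimizing path in a fixed enumeration. Both depend on finitely many weights. Comparison with monotone paths gives the following for $r\ge1$.

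* A subpath of $\gamma$ from $y$ to $y'$ has at most $(b/a)\|y-y'\|_1$ edges.
* The path $\gamma$ has at most $Cr$ vertices in any $B_r(z)$, and at most $Cr$ vertices within distance $r$ of $A_+\cup A_-$.
* Changing $\omega_{B_r(z)}$ changes $T$ by at most $4br$.

For $\Sigma\ge1$, call $\phi\in C^1(\mathbb R)$ *$\Sigma$-admissible* if
$$0<\phi'\le1,\qquad \log\phi'\text{ is }\tfrac1\Sigma\text{-Lipschitz},\qquad \operatorname{Var}\phi(T)\le1 .$$
For such $\phi$ put
$$F=\phi(T),\qquad \psi_z=\phi'(T)\mathbf 1\{z\in\gamma\},\qquad q_z=\mathbb E\psi_z .$$
Our main task is to show that $q$ is small in $\ell^2$. We first relate $\psi$ to the effect of local modifications, in the spirit of van den Berg and Kesten [13].

**Tight segments.** Choose $a'>a$ and $p\in(0,1/2)$ with $p':=G([a,a'])+p<\vec p_c$. An edge is *light* if $\omega_e\le a'$. A *segment* is a self-avoiding path with $\kappa$ edges. It is *tight* if it is monotone and all its edges are light.

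Let $\theta$ be the expected number of endpoints of tight segments from $0$ when edges are light independently with probability $p'$. By exponential decay we can fix $\kappa$ with $\theta(2\kappa+1)^2\le1/16$.

Let $\mathcal B_i(z)$ be the event that some self-avoiding path from $z$, made of $i$ consecutive segments, has at least $i/2$ of them tight. Suppose edges are light independently, each with probability at most $p'$. Sum over which segments are tight and over their endpoints, and apply the BK inequality. This gives
$$\mathbb P(\mathcal B_i(z))\le2^i\big(\theta(2\kappa+1)^2\big)^{i/2}\le2^{-i}.\tag{1}$$

**Slack vertices.** A non-tight segment from $y$ to $y'$ has weight at least $a\|y-y'\|_1+2\delta_0$, where $2\delta_0=\min\{a'-a,2a\}$. Put $\square_y=B_\kappa(y)$, and let $\delta_1$ be $\delta_0/2$ divided by the number of edges of $\square_y$. Call $\square_y$ *low* if all its weights are at most $a+\delta_1$, and *high* if all are at least $b-\delta_1$. Define
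$$\zeta_y=\frac{\mathbf 1\{\square_y\text{ high}\}}{\mathbb P(\square_y\text{ high})}-\frac{\mathbf 1\{\square_y\text{ low}\}}{\mathbb P(\square_y\text{ low})},\qquad \Delta_y=\mathbb E[F\zeta_y\mid\text{all weights except }\omega_{\square_y}]\ge0 .$$

Call $y\in\gamma$ *slack* if the next $\kappa$ edges of $\gamma$ exist and form a non-tight segment. In that case, making $\square_y$ low lowers $T$ by at least $\delta_0$, since the segment can be replaced by a monotone path. Making $\square_y$ high lowers $T$ by at most $\delta_0/2$. Hence
$$\phi'(T)\mathbf 1\{y\text{ is slack}\}\le C\Delta_y.\tag{2}$$
Raising a low box changes $T$ only if $\gamma$ meets the box, so
$$I_y:=\mathbb E\Delta_y=\mathbb E[F\zeta_y]\le C\sum_{z\in\square_y}q_z.\tag{3}$$
Finally, $\zeta_y$ is bounded and centred. So for any $\sigma$-field $\mathcal F$ determined by the weights other than $\omega_{\square_y}$,
$$\|\mathbb E[\Delta_y\mid\mathcal F]\|_2\le C\,\big\|\mathbb E[F\mid\mathcal F,\omega_{\square_y}]-\mathbb E[F\mid\mathcal F]\big\|_2.\tag{4}$$

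**An a priori bound.** For $z\in\gamma$, cut the part of $\gamma$ after $z$ into consecutive segments and a shorter remainder. Let $\nu(z)$ be the number of segments in the initial run of tight ones.

Let $\mathcal S$ be an independent random set containing each edge independently with probability $p$, and write $\mathbb E_*=\mathbb E[\,\cdot\mid\mathcal S,\omega_{\mathcal S}]$. For a family $\Psi=(\Psi_z)$ of functions of $\omega$, set
$$\|\Psi\|_*^2=\sum_z\|\mathbb E_*\Psi_z\|_2^2\ \ge\ \sum_z(\mathbb E\Psi_z)^2 .$$

**Lemma 3.** We have $\|(\psi_z\mathbf 1\{\nu(z)\ge i\})_z\|_*\le Ce^{-ci}$ for $i\ge0$. In particular, $\|q\|_2\le\|\psi\|_*\le C$.

*Proof.* It suffices to treat $\nu(z)=i$. Put $k=(i+1)\kappa$. By (1) and the choice of $p'$,
$$\text{for each fixed }\omega,\text{ the average of }\mathbb E_*\mathbf 1_{\mathcal B_i(z)}\text{ over }\mathcal S\text{ is at most }2^{-i}.\tag{5}$$
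Let $\Psi_z$ indicate that $z\in\gamma$, $\nu(z)=i$, and fewer than $k$ edges of $\gamma$ follow $z$. By (2),
$$\psi_z\mathbf 1\{\nu(z)=i\}\le\Psi_z+C\sum_{|v|\le i\kappa}\mathbf 1_{\mathcal B_i(z)}\Delta_{z+v}.$$
We have $\Psi_z\le\mathbf 1_{\mathcal B_i(z)}$ and $\sum_z\Psi_z\le\kappa$. So (5) gives $\|\Psi\|_*^2=\sum_z\mathbb E[\Psi_z\mathbb E_*\Psi_z]\le\kappa2^{-i}$.

Now fix $v$, and let $h_z=\mathbb E[\Delta_{z+v}\mid\mathcal S,\omega_{\mathcal S},\omega_{B_k(z)}]$. This function does not depend on the part of $\mathcal S$ in $B_k(z)$, whereas $\mathbb E_*\mathbf 1_{\mathcal B_i(z)}$ depends on $\mathcal S$ only through that part. Conditional Cauchy–Schwarz and (5) give
$$\|\mathbb E_*[\mathbf 1_{\mathcal B_i(z)}\Delta_{z+v}]\|_2^2\le\mathbb E\big[h_z^2\,\mathbb E_*\mathbf 1_{\mathcal B_i(z)}\big]\le2^{-i}\,\mathbb Eh_z^2 .$$
By (4), identifying boxes with their edge sets,
$$\sum_z\mathbb Eh_z^2\le C\sum_z\sum_{S:\,S\cap\square_{z+v}\ne\emptyset}p^{|S\setminus B_k(z)|}\|F_S\|_2^2\le C\sum_S|S|\,p^{(|S|-Ck^2)_+}\|F_S\|_2^2\le Ck^2 .$$
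Summing over $v$ gives the bound $Ck^32^{-i/2}$. ∎

## 3. Three lemmas

The first lemma is a small-ball estimate. Its proof adapts the logarithmic perturbations of [5, 7, 8].

**Lemma 4.** There is a function $\alpha(r)\to0$ with the following property. Let $z\in D'\subset\mathbb Z^2$, and suppose $D'\cap B_r(z)$ is a rectangle. Give its edges independent weights with law $G$, and fix all other weights in $[a,b]$. Let $X<\infty$ be the passage time in $D'$ from $z$ to a set disjoint from $B_r(z)$. Then
$$\sup_t\mathbb P(t\le X\le t+1)\le\alpha(r).$$

*Proof.* Put $\lambda=(\log r)^{-3/4}$. Mark each $y\in B_{r-\kappa}(z)$ independently with probability $\lambda_y=\lambda/(1+|y-z|)$. For each marked $y$, take a fresh independent sample of the weights of $\square_y\cap D'$, and replace each weight there by its minimum with the fresh one. Let $X'$ be the new passage time.

First apply this operation only to the $y$ in one residue class modulo $2\kappa+1$. Their boxes are disjoint, so the new law has density $\prod_y(1-\lambda_y+\lambda_y\varrho_y)$ with respect to the old one. Here the $\varrho_y$ are independent, have mean $1$ and are bounded by $C$. The second moment of this density is at most $\exp(C\lambda^2\log r)$, which tends to $1$. Markov kernels contract total variation, so applying all the classes in turn changes the law by $o(1)$ in total variation.

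Next consider the first $\lfloor r/\kappa\rfloor$ segments of a geodesic for $X$. By (1), with probability $1-o(1)$, at least $i/2$ of the first $i$ segments are non-tight for every $\sqrt r\le i\le r/\kappa$. Summation by parts then gives $\sum_{i\text{ non-tight}}1/i\ge c\log r$.

With probability at least $c\lambda/i$, the starting point of segment $i$ is marked and its fresh sample is low. Given $\omega$, these events are independent. Each occurrence on a non-tight segment saves at least $\delta_0$, and the savings add because weights only decrease. Since $\lambda\log r\to\infty$, we get $X'<X-1$ with probability $1-o(1)$. Thus, uniformly in all the data,
$$\mathbb P(X\le t+1)\le\mathbb P(X'<t)+o(1)\le\mathbb P(X<t)+o(1).\qquad∎$$

Put $C_0=\lceil20b/a\rceil$. Call $u$ *$L$-bulk* if $B_{C_0L}(u)\subset D\setminus(A_+\cup A_-)$. For such $u$ let $\Lambda=B_L(u)$. An *exterior path* is a path in $D$ that uses no edge of $\Lambda$ and meets $\Lambda$ at most at its endpoints.

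For $\sigma\in\{+,-\}$, let $\mathcal A^\sigma$ be the $\sigma$-field generated by the minimal weights of exterior paths between pairs of boundary vertices of $\Lambda$, and from $A_\sigma$ to each boundary vertex. It is independent of $\omega_\Lambda$. Set
$$W_u^\sigma=\mathbb E[F\mid\mathcal A^\sigma,\omega_\Lambda]-\mathbb E[F\mid\mathcal A^\sigma],\qquad V_u=\|W_u^+\|_2^2+\|W_u^-\|_2^2 .$$

**Lemma 5.** $\sum_{u\ L\text{-bulk}}V_u\le CL^2$.

*Proof.* Take bulk centres with $|u-u'|\ge C_0L$, and let $\Lambda,\Lambda'$ be their boxes. Condition on all weights except $\omega_\Lambda$ and $\omega_{\Lambda'}$. This determines the passage time $t$ from $A_\sigma$ to $\Lambda\cup\Lambda'$. Say it is attained at $\Lambda$.

Walking around $\Lambda$ shows that the exterior times between its boundary vertices are at most $10bL$, and that those from $A_\sigma$ are at most $t+10bL$. An exterior path through $\Lambda'$ costs at least $18bL$ in the first case and $t+18bL$ in the second. So $W_u^\sigma$ does not depend on $\omega_{\Lambda'}$. Since $W_{u'}^\sigma$ has mean zero in $\omega_{\Lambda'}$, the two are orthogonal.

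Also $\mathbb EW_u^\sigma=0$ and $\mathbb E[FW_u^\sigma]=\|W_u^\sigma\|_2^2$. Apply Bessel's inequality to $F-\mathbb EF$ in each residue class modulo $C_0L$. ∎

The third lemma is an entropy power inequality that uses only the order of the values. Its proof is inspired by Peres's use of signs in the noise stability of weighted majority [14], and by Rioul's transport proof of the entropy power inequality [15]. We write $H$ for Shannon entropy and $h$ for differential entropy.

**Lemma 6.** Let $\tau$ be a function of independent $\xi_1,\xi_2$ taking finitely many real values. Let $\tau^1,\tau^2,\tau^{12}$ be its values when $\xi_1$, $\xi_2$, or both are replaced by fixed independent copies. Put
$$\mathcal N=\{\tau^1=\tau\}\cup\{\tau^2=\tau\}\cup\{\tau^1<\tau,\ \tau^2<\tau,\ \tau^{12}\ge\tau\}.$$
Then
$$H(\tau)\ge\tfrac12\big(H(\tau\mid\xi_1)+H(\tau\mid\xi_2)\big)+0.45\log2-8\,\mathbb P(\mathcal N).$$

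*Proof.* Place the four values at the corners of a square. At each corner, multiply the signs of the differences with its two neighbours.

Suppose no side has a tie. The four products then sum to $0$ unless there are two local maxima, and in that case $\mathcal N$ occurs as seen from the smaller maximum. So the sum is at most $4$, and it vanishes unless $\mathcal N$ occurs at some corner. By symmetry of the corners,
$$\mathbb E[\operatorname{sgn}(\tau-\tau^1)\operatorname{sgn}(\tau-\tau^2)]\le4\,\mathbb P(\mathcal N).$$

Let $\vartheta$ be an independent uniform variable on $[0,1]$, and let $\Phi$ be the normal distribution function. Let $Z$ be the value of $\Phi^{-1}(\mathbb P(\tau<t)+\vartheta\,\mathbb P(\tau=t))$ at $t=\tau$. Then $Z$ is standard normal, determines $\tau$, and is conditionally independent of $(\xi_1,\xi_2)$ given $\tau$. Hence
$$H(\tau)-H(\tau\mid\xi_i)=h(Z)-h(Z\mid\xi_i).$$

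Define $Z^i$ from $\tau^i$ in the same way, with fresh uniforms, and put $U_i=\mathbb E[\operatorname{sgn}(Z-Z^i)\mid\xi_1,\xi_2,\vartheta]$. Given $\xi_{3-i}$, the variables $Z$ and $Z^i$ are i.i.d. and continuous. So $U_i$ is uniform on $[-1,1]$, and $\mathbb E|Z-Z^i|=2\mathbb E[ZU_i]$. Allowing for ties, $\mathbb E[U_1U_2]\le5\mathbb P(\mathcal N)$. Therefore
$$\tfrac12\sum_{i}\mathbb E|Z-Z^i|=\mathbb E[Z(U_1+U_2)]\le\sqrt{\tfrac23\big(1+15\,\mathbb P(\mathcal N)\big)}.$$

If $Y,Y'$ are i.i.d. with density $f$ and distribution function $\Gamma$, Jensen's inequality gives
$$h(Y)-2=\mathbb E\log\frac{\Gamma(Y)(1-\Gamma(Y))}{f(Y)}\le\log\int\Gamma(1-\Gamma)=\log\tfrac12\mathbb E|Y-Y'|.$$
Apply this conditionally on each $\xi_i$ and use Jensen again. Since $h(Z)=\frac12\log(2\pi e)$,
$$h(Z)-\tfrac12\sum_ih(Z\mid\xi_i)\ge\tfrac12\log\frac{12\pi}{e^3}-\tfrac12\log\big(1+15\,\mathbb P(\mathcal N)\big).$$
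Finally, $\frac12\log(12\pi/e^3)>0.314>0.45\log2$. ∎

## 4. The estimate in one box

Fix integers $R\ge1$, $\ell\ge\max\{R^2,(R+2)\kappa\}$ and $L\ge10\ell$. Let $\phi$ be $L$-admissible and let $u$ be $L$-bulk. Put $\Lambda=B_L(u)$, $\Lambda^\circ=B_{L-2\ell}(u)$ and $V=V_u$.

Let $w$ be the value of $\phi'(T)$ after all weights of $\Lambda$ are set to $b$. Then
$$cw\le\phi'(t)\le Cw\tag{6}$$
for all $t$ between the extreme values that $T$ takes as $\omega_\Lambda$ varies. Write $\mu(\mathcal E)=\mathbb E[w\mathbf 1_{\mathcal E}]$ and $\mu[f]=\mathbb E[wf]$. Since $w$ does not depend on $\omega_\Lambda$, the measure $\mu$ is invariant under exchanging weights in $\Lambda$ with independent copies.

The *position* of an edge is the first coordinate of its midpoint. The *slab* $S(x,x')$ consists of the edges of $\Lambda$ with position in the open interval $(x,x')$. Let $\mathcal F^\sigma_x$ be generated by $\mathcal A^\sigma$ and the weights of the edges of $\Lambda$ with position at most $x$. Let $\Lambda_{\ge x}$ and $\Lambda_{\le x}$ be the sets of vertices of $\Lambda$ with first coordinate at least $x$ and at most $x$.

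**Labels and cuts.** A *label in column $x$* is a pair $j=(z,\sigma)\in\Lambda^\circ\times\{+,-\}$ with $z_1=x$. Define
$$X_j=b+\big(\text{passage time from }A_\sigma\text{ to }z-e_1\text{ in }D\setminus\Lambda_{\ge x}\big),$$
$$Y_j=b+\big(\text{passage time from }z+e_1\text{ to }A_{-\sigma}\text{ in }D\setminus\Lambda_{\le x}\big).$$
Decomposing paths into edges of $\Lambda$ and exterior paths shows that $X_j$ is determined by $\mathcal A^\sigma$ and the weights of $\Lambda$ at positions less than $x$. The mirror statement holds for $Y_j$, with $\mathcal A^{-\sigma}$. We always have $T\le X_j+Y_j$. Moving $z$ one step vertically changes each of $X_j,Y_j$ by at most $b$.

Traverse $\gamma$ from $A_\sigma$. Call $j$ a *cut* if $z\in\gamma$, $\nu(z)\le R$, and $\gamma$ has vertices $z',z''$, in this order and possibly equal, such that:

* $z'$ and $z''$ lie in column $x$, within distance $R^2$ of $z$;
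* the part of $\gamma$ strictly before $z'$ avoids $\Lambda_{\ge x}$;
* the part of $\gamma$ strictly after $z''$ avoids $\Lambda_{\le x}$.

The first of these parts ends at $z'-e_1$, and the second starts at $z''+e_1$. Let $t',t''$ be their weights. Put $K_0=b(1+R^2)$ and $K=2K_0+1$. Then $X_j\le t'+K_0$, $Y_j\le t''+K_0$ and $t'+t''\le T\le X_j+Y_j$. In particular $t'\le X_j+K_0$. So a cut satisfies
$$X_j+Y_j\le T+K-1,\tag{7}$$
$$\text{changing the weights on an edge set }S\text{ raises }X_j\text{ by at most }K+b|\gamma\cap S|.\tag{8}$$
Statement (8) also holds for $Y_j$.

Let $\mathcal G_x$ be the event that column $x$ contains a cut. On this event, let $J_x$ be the first such cut in a fixed order. Let $\mathcal H_x\supset\mathcal G_x$ be the event that $\gamma$ has a vertex $z\in\Lambda$ with $|z_1-x|\le\ell$. With sums over $x\in\mathbb Z$, put
$$M=\frac1L\sum_x\mu(\mathcal H_x),\qquad M^{\rm err}=\frac1L\sum_x\mu(\mathcal H_x\setminus\mathcal G_x),\qquad N=\frac1L\,\mu\big[|\gamma\cap\Lambda|\big].$$

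**Proposition 7.** For every $\eta>0$ and $R\ge1$ there is $\ell=\ell(\eta,R)$ such that, in the setting above,
$$M\le10^{20}M^{\rm err}+\eta\,(N+\sqrt V).$$

*Proof.* Put $\delta=10^{-20}$. If the conclusion fails, then $M>0$ and
$$M^{\rm err}\le\delta M,\qquad N+\sqrt V\le M/\eta.\tag{9}$$
We will use the counting bounds
$$\sum_x\mu(\mathcal G_x)\le LN,\qquad\sum_x\mu\big[|\gamma\cap S(x-r,x)|\big]\le rLN.\tag{10}$$

**Step 1: choosing a range of scales.** For a label $j=(z,\sigma)$ in column $x$, let
$$g_j^\rho=\mathbb E\big[w\mathbf 1\{\mathcal G_x,\ J_x=j\}\mid\mathcal F^\sigma_{x-\rho}\big].$$
This is a reverse martingale in $\rho$. With $\rho_0=(R+2)\kappa$, we claim that
$$\sum_j\|g_j^{\rho_0}\|_2^2\le C(R)\,V.\tag{11}$$

If $j$ is a cut, some $y\in B_{R\kappa}(z)$ is slack. By (2), (6) and Jensen's inequality,
$$\|g_j^{\rho_0}\|_2\le C\sum_{y\in B_{R\kappa}(z)}\big\|\mathbb E[\Delta_y\mid\mathcal F^\sigma_{y_1-\kappa-1}]\big\|_2 .$$
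All these boxes $\square_y$ lie in $\Lambda$. Order the $y$ in one residue class modulo $2\kappa+1$ lexicographically. Enlarge $\mathcal F^\sigma_{y_1-\kappa-1}$ by the weights of the earlier boxes, and apply (4). The resulting increments of $F$ belong to a single filtration lying between $\mathcal A^\sigma$ and $\mathcal A^\sigma\vee\sigma(\omega_\Lambda)$. Their squared norms therefore sum to at most $V$, which proves (11).

Given $\rho_{i-1}$, choose a power of two $r_i>\rho_{i-1}$, large in terms of $\eta$, $R$ and $G$, such that
$$(2K+2+b\rho_{i-1})\,\alpha(r_i-2)\le\delta\eta/2.\tag{12}$$
Set $\rho_i=r_i^{100}$. Take $P=P(\eta,R)$ large and put $\ell=\rho_P$. These choices depend only on $\eta$, $R$ and $G$.

By (11) and orthogonality of martingale increments, some $1\le i\le P$ satisfies
$$\sum_j\|g_j^{\rho_{i-1}}-g_j^{\rho_i}\|_2^2\le C(R)V/P .$$
We can choose the same $i$ for the mirror quantities, which condition on $\mathcal A^{-\sigma}$ and the weights to the right. Write $\rho=\rho_{i-1}$, $r_*=r_i$ and $r^*=\rho_i$. There are at most $CL^2$ labels. So for $P$ large, Cauchy–Schwarz and (9) give
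$$\sum_j\|g_j^\rho-g_j^r\|_2\le\delta LM/2\qquad\text{for all }\rho\le r\le r^*.\tag{13}$$

**Step 2: resampling improves the route to a cut half of the time.** Fix an integer $r\in[r_*,r^*]$. For each $x$, let $\omega^1$ and $\omega^2$ be obtained from $\omega$ by resampling $S(x-r,x)$ and $S(x,x+r)$ respectively. With $J=J_x(\omega)$, define
$$\mathcal E^1_{x,r}=\mathcal G_x\cap\{X_J(\omega^1)<X_J(\omega)-K\},\qquad\mathcal E^2_{x,r}=\mathcal G_x\cap\{Y_J(\omega^2)<Y_J(\omega)-K\}.$$
We claim that, for $i=1,2$,
$$\sum_x\mu(\mathcal E^i_{x,r})\ge\tfrac12\sum_x\mu(\mathcal G_x)-\delta LM.\tag{14}$$

By symmetry take $i=1$. Let $\Gamma_j(t)=\mathbb P(X_j\le t\mid\mathcal F^\sigma_{x-r})$. This is also the conditional distribution function of $X_j(\omega^1)$ given $\omega$. Apply Lemma 4 at $z-e_1$ with $D'=D\setminus\Lambda_{\ge x}$. It shows that this distribution gives mass at most $\alpha_*=\alpha(r_*-2)$ to every closed unit interval. Hence
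$$\mathbb P\big(X_j(\omega^1)<X_j-K\mid\omega\big)\ge\Gamma_j(X_j)-(K+1)\alpha_* .$$

Let $\bar\Gamma_j=\mathbb E[\Gamma_j(X_j)\mid\mathcal F^\sigma_{x-\rho}]$. This is the average of $\Gamma_j(X_j)$ over a resampling of the thin slab $S(x-\rho,x)$. That resampling leaves the function $\Gamma_j$ unchanged. So if $j$ is a cut, (8) gives
$$\Gamma_j(X_j)\ge\bar\Gamma_j-\big(K+1+b|\gamma\cap S(x-\rho,x)|\big)\alpha_* .$$

We have $0\le\bar\Gamma_j\le1$ and $\mathbb E[\bar\Gamma_j\mid\mathcal F^\sigma_{x-r}]\ge1/2$. Therefore
$$\mu\big[\mathbf 1\{\mathcal G_x,J_x=j\}\bar\Gamma_j\big]=\mathbb E[g_j^\rho\bar\Gamma_j]\ge\tfrac12\mu(\mathcal G_x,J_x=j)-\|g_j^\rho-g_j^r\|_2 .$$
Combine the last three displays and sum over $j$. By (9), (10), (12) and (13), the errors total at most $\delta LM$. This proves (14).

**Step 3: improvements on the two sides combine.** Let $\tau=\lfloor T\rfloor$. Let $\tau^1,\tau^2,\tau^{12}$ be its values after resampling the left slab, the right slab, or both. By (7) and $T\le X_j+Y_j$,
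$$\mathcal E^i_{x,r}\subset\{\tau^i<\tau\},\qquad\mathcal E^1_{x,r}\cap\mathcal E^2_{x,r}\subset\{\tau^{12}<\tau\}.\tag{15}$$
Consider the disjoint union
$$\mathcal D^i_{x,r}=\big(\{\tau^i<\tau\}\setminus\mathcal E^i_{x,r}\big)\cup\big(\mathcal H_x\cap\{\tau^i=\tau\}\big).$$

Resampling a slab can raise $T$ only if $\gamma$ uses the slab. Thus $\{\tau^i>\tau\}$, $\mathcal H_x\cap\{\tau^i=\tau\}$ and $\mathcal E^i_{x,r}$ are disjoint subsets of $\mathcal H_x$. Exchangeability gives $\mu(\tau^i<\tau)=\mu(\tau^i>\tau)$. It follows that $\mu(\mathcal D^i_{x,r})\le\mu(\mathcal H_x)-2\mu(\mathcal E^i_{x,r})$. By (9) and (14),
$$\sum_x\mu(\mathcal D^i_{x,r})\le3\delta LM.\tag{16}$$

Let $\mathcal N_{x,r}$ be the event of Lemma 6 for these two slabs. By (15), $\mathcal H_x\cap\mathcal N_{x,r}\subset\mathcal D^1_{x,r}\cup\mathcal D^2_{x,r}$. Hence, for every integer $r\in[r_*,r^*]$,
$$\sum_x\mu(\mathcal H_x\cap\mathcal N_{x,r})\le6\delta LM.\tag{17}$$

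**Step 4: entropy growth.** From now on $r=r^*$ and $S_x=S(x-r,x)$. Let $\mathcal O_x$ be generated by all weights outside $S_x$.

Bisect $(x-r,x)$ repeatedly, for $k=\log_2(r/r_*)=0.99\log_2r$ generations. Describe each interval that gets bisected by its midpoint $y$ and its half-length $r'\in[r_*,r]$. Let $n_x$ be the average of $\mathbb P(\mathcal N_{y,r'}\mid\mathcal O_x)$ over a uniform generation and a uniform interval in that generation.

Fix the weights outside $S_x$. For each bisected interval, apply Lemma 6 conditionally on the weights outside its two half-slabs. Conditioning on the vertical edges between the halves can only reduce entropy. So the lemma compares the entropy of $\tau$ given the outside of a slab with the average of the same quantity for its two halves. Telescoping over the generations, the entropy $H_x$ of the conditional law of $\tau$ given $\mathcal O_x$ satisfies
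$$H_x\ge k\,(0.45\log2-8n_x).\tag{18}$$

We next bound $n_x$. Let $\omega^1$ resample $S_x$, and let $y\in[x-r,x]$. Suppose $\omega\in\mathcal G_x$ but $\omega^1\notin\mathcal H_y$. Then $\gamma(\omega^1)$ avoids $S_x$, so $\tau\le\tau^1$, and also $\omega^1\notin\mathcal G_x$.

If $\tau=\tau^1$, the pair $(\omega,\omega^1)$ lies in the second part of $\mathcal D^1_{x,r}$. Otherwise the exchanged pair lies in its first part. Thus
$$\mu\big[\mathbf 1_{\mathcal G_x}\mathbb P(\mathcal N_{y,r'}\mid\mathcal O_x)\big]\le\mu(\mathcal D^1_{x,r})+\mu(\mathcal H_y\cap\mathcal N_{y,r'}).$$
By (16) and (17), $\sum_x\mu[\mathbf 1_{\mathcal G_x}n_x]\le9\delta LM$.

Put $f_x(\omega)=\mathbb P(\mathcal D^1_{x,r}\mid\omega)$, and define the $\mathcal O_x$-measurable event
$$\mathcal U_x=\Big\{n_x+\mathbb E[f_x\mid\mathcal O_x]\le10^{-10},\quad\mathbb E\big[|\gamma\cap S_x|\,\big|\,\mathcal O_x\big]\le r^2\Big\}.$$
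For large $r$, Markov's inequality with (9), (10) and (16) gives
$$\sum_x\mu(\mathcal U_x)\ge\Big(1-\delta-12\cdot10^{-10}-\frac1{\eta r}\Big)LM\ge\frac{LM}2.\tag{19}$$
On $\mathcal U_x$, (18) gives $H_x\ge0.44\log r$.

**Step 5: one label detects a large fluctuation.** Let $s=\lceil r^{0.4}\rceil$. Fix a set of at most $CL/s$ rows of $\Lambda^\circ$ such that every row of $\Lambda^\circ$ is within distance $s$ of one of them. Labels in these rows are *net labels*. There are at most $CL^2/s$ net labels in total.

Fix a configuration outside $S_x$ that belongs to $\mathcal U_x$. Write $\mathbf P,\mathbf E$ for probability and expectation over $\omega_{S_x}$, and put $\beta(t)=\mathbf P(\tau<t)$. We claim that there are a net label $j$ in column $x$ and an integer $t$ such that
$$\begin{gathered}10^{-3}\le\beta(t)\le1-10^{-3},\\ \mathbf P(X_j+Y_j\le t+2bs)\ge\beta(t)-10^{-7},\\ \mathbf P\big(T\le t+(2b+1)s\big)\le\beta(t)+10^{-7}.\end{gathered}\tag{20}$$

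Let $\mathcal Z$ be the set of integers $t$ with $\mathbf P(t\le\tau\le t+(2b+1)s)>10^{-7}$. Then $|\mathcal Z|\le Cs\le r^{0.41}$.

Resampling $S_x$ raises $T$ by at most $b|\gamma\cap S_x|$. By exchangeability, $\mathbf E|\tau-\tau^1|\le Cr^2$. So $\mathbf E|\tau-t_0|\le Cr^2$ for some integer $t_0$.

Compare the law of $\tau$ with the sub-probability weights equal to $\frac12r^{-0.41}$ on $\mathcal Z$ and to $c(1+|t-t_0|)^{-2}$ elsewhere. Gibbs' inequality and the bound $\log(1+y)\le2\log r+(1+y)/r^2$ give
$$0.44\log r\le H_x\le C+0.41\log r+4\,\mathbf P(\tau\notin\mathcal Z)\log r .$$
Hence $\mathbf P(\tau\notin\mathcal Z)\ge0.005$ for large $r$. On the other hand,
$$\mathbf P\big(\beta(\tau)>1-10^{-3}\big)\le10^{-3},\qquad\mathbf P\big(\tau\notin\mathcal Z,\ \beta(\tau)<10^{-3}\big)\le10^{-3}+10^{-7},$$
and $\mathbf P(f_x>10^{-7})\le10^{-3}$ by Markov's inequality.

So some slab configuration has $t:=\tau\notin\mathcal Z$, $\beta(t)\in[10^{-3},1-10^{-3}]$ and $f_x\le10^{-7}$. This gives the first and third lines of (20).

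For this configuration, $\mathbb P(\mathcal E^1_{x,r}\mid\omega)\ge\beta(t)-10^{-7}>0$. In particular $\mathcal G_x$ holds. By (7), its cut $j'=J_x$ satisfies $\mathbf P(X_{j'}+Y_{j'}<t)\ge\beta(t)-10^{-7}$. Moving $j'$ to a nearby net label costs at most $2bs$. This proves (20).

Choose the first valid pair $(j,t)$ in a fixed enumeration. This partitions $\mathcal U_x$ into $\mathcal O_x$-measurable sets $\mathcal U_{x,j}$ according to the chosen label.

**Step 6: shared fluctuations give too much variance.** Let $j=(z,\sigma)$. Take two outside configurations $\xi,\xi'\in\mathcal U_{x,j}$ with the same $\mathcal F^\sigma_{x-r}$-data. Use primes for quantities belonging to $\xi'$, and regard $T,T'$ as functions of the same slab weights.

The function $X_j$ is the same for $\xi$ and $\xi'$, while $Y_j$ and $Y_j'$ are constants. So the two events in the second line of (20) are nested. Let $\beta,\beta'$ be the two values in the first line. For $v\in t+2bs+[0,s]$ and $v'\in t'+2bs+[0,s]$ we get
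$$\operatorname{Cov}_{\mathbf P}\big(\mathbf 1\{T\le v\},\mathbf 1\{T'\le v'\}\big)\ge\min\{\beta,\beta'\}-\beta\beta'-4\cdot10^{-7}\ge6\cdot10^{-7}.$$
For all other $v,v'$ this covariance is nonnegative, by the Harris inequality. Integrating against $\phi'(v)\phi'(v')\,dv\,dv'$ and using (6),
$$\operatorname{Cov}_{\mathbf P}(F,F')\ge c\,s^2ww'.\tag{21}$$
For an arbitrary pair of outside configurations, $\operatorname{Cov}_{\mathbf P}(F,F')\ge0$, again by Harris.

Now sample $\xi,\xi'$ conditionally independently given $\mathcal F=\mathcal F^\sigma_{x-r}$. With sums over the net labels of sign $\sigma$ in column $x$, (21) gives
$$\begin{aligned}\big\|\mathbb E[F\mid\mathcal F,\omega_{S_x}]-\mathbb E[F\mid\mathcal F]\big\|_2^2&=\mathbb E\operatorname{Cov}_{\mathbf P}(F,F')\\&\ge cs^2\sum_j\mathbb E\Big[\mathbb E[w\mathbf 1_{\mathcal U_{x,j}}\mid\mathcal F]^2\Big]\ge cs^2\sum_j\mu(\mathcal U_{x,j})^2 .\end{aligned}$$
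For fixed $\sigma$ and $x$ in one residue class modulo $r$, the left sides are squared norms of orthogonal increments of $W_u^\sigma$. Sum over $x$ and $\sigma$, and use Cauchy–Schwarz and (19):
$$rV\ge cs^2\cdot\frac s{L^2}\cdot(LM)^2 .$$
Thus $V\ge cr^{0.2}M^2$. Since $r$ is large in terms of $\eta$, this contradicts (9). ∎

## 5. Summing over boxes

For even $L$, let $\bar q^L_u$ be the average of $q$ over $B_{L/2}(u)$.

**Proposition 8.** For every $\eta\in(0,1)$ there is $L_*=L_*(\eta)$ with the following property. For all $D$, $A_\pm$ and every $L_*$-admissible $\phi$, some even $L\le L_*$ satisfies
$$\sum_{u\ L\text{-bulk}}(\bar q_u^L)^2\le C\eta^2 .$$

*Proof.* First fix $R,\ell,L$ as in Section 4. Call $z\in\gamma$ *exceptional* if $\nu(z)>R$, or if the nearest vertex of $\gamma$ directly above $z$ is at a distance in $(R,2C_0L]$. We claim that, deterministically,
$$\#\{x:\mathcal H_x\setminus\mathcal G_x\text{ occurs}\}\le C\ell\,|\gamma\cap(\Lambda\setminus\Lambda^\circ)|+\sum_{z\in\gamma\cap B_{C_0L}(u)}\Big(\frac1R+\mathbf 1\{z\text{ exceptional}\}\Big).\tag{22}$$

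We may assume that $\gamma$ meets $\Lambda$. Let $\gamma^\Lambda\subset B_{C_0L}(u)$ be the subpath between its first and last visits to $\Lambda$. Among the columns where $\mathcal H_x$ occurs, discard the following.

* Columns in which $\gamma$ misses $\Lambda^\circ$. Each maximal subpath of $\gamma$ in $\Lambda$ starts on the boundary and projects to an interval. So there are at most $(2\ell+1)|\gamma\cap(\Lambda\setminus\Lambda^\circ)|$ such columns.
* Columns within $(b/a)R^2$ of the leftmost or rightmost column of $\gamma^\Lambda$. There are at most $C\ell$ of these.
* Columns that contain, within $B_{C_0L}(u)$, an exceptional vertex or more than $R$ vertices of $\gamma$.

The number discarded is at most the right side of (22). In a remaining column, the vertices of $\gamma^\Lambda$ span a distance at most $R^2$. The part of $\gamma^\Lambda$ between its first and last visits to the column therefore has at most $(b/a)R^2$ edges, and reaches neither extreme column.

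The parts before and after it must then lie strictly on opposite sides of the column. So any vertex of $\gamma\cap\Lambda^\circ$ in the column gives a cut, for a suitable sign $\sigma$. This proves (22).

Put $q^{\rm exc}_z=\mathbb E[\psi_z\mathbf 1\{z\text{ exceptional}\}]$. Regard $M,M^{\rm err},N,V$ as functions of $u$, and let $\|\cdot\|$ be the $\ell^2$ norm over $L$-bulk $u$. Young's convolution inequality, (6), (22) and Lemmas 3 and 5 give
$$\|M^{\rm err}\|\le CL\Big(\frac{\ell^2}L+\frac1R+\|q^{\rm exc}\|_2\Big),\qquad\|N\|+\|\sqrt V\|\le CL .$$
With $\ell=\ell(\eta,R)$, Proposition 7 yields
$$\frac{\|M\|}L\le C\Big(\eta+\frac{\ell^2}L+\frac1R+\|q^{\rm exc}\|_2\Big).\tag{23}$$
The analogous bound holds for $M'$, defined with rows in place of columns.

Now take $R_1=\lceil1/\eta\rceil$. Recursively set $\ell_i=\ell(\eta,R_i)$, choose an even $L_i\ge10\ell_i^2/\eta$, and set $R_{i+1}=2C_0L_i$. Stop at $i=\lceil\eta^{-2}\rceil$, and let $L_*$ be the last $L_i$.

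The intervals $(R_i,2C_0L_i]$ are disjoint. The corresponding vertical-gap contributions to $q^{\rm exc}$ are thus nonnegative functions whose sum is at most $q$. So their squared norms sum to at most $\|q\|_2^2\le C$. The same holds for horizontal gaps. For some $i$, both contributions have norm at most $C\eta$.

By Lemma 3, the contribution of $\nu(z)>R_i$ also has norm at most $C\eta$. Thus (23) gives $\|M\|+\|M'\|\le C\eta L$ for $L=L_i$.

Finally, if $\gamma$ meets $B_{L/2}(u)$, it has at most $CL$ vertices there, and it visits at least $L/2$ columns or $L/2$ rows of $\Lambda$. Hence $\bar q^L_u\le C(M_u+M'_u)/L$. ∎

In the whole plane the averaging can be removed by translating the endpoints, an idea used in [16, 17].

**Corollary 9.** Let $D=\mathbb Z^2$. Then $\|q\|_2\to0$ as $\Sigma\to\infty$, uniformly over $A_\pm$ and over $\Sigma$-admissible $\phi$ with $\phi'\le1/\Sigma$.

*Proof.* Fix $\eta$, let $\Sigma\ge L_*(\eta)$, and take $L$ from Proposition 8. The path $\gamma$ has at most $CL$ vertices within distance $(C_0+1)L$ of $A_+\cup A_-$. So the non-bulk values of $\bar q^L$ sum to at most $CL/\Sigma$. By (3), the corresponding average $\bar I^L$ of $I$ satisfies
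$$\|\bar I^L\|_2\le C\|\bar q^L\|_2\le C(\eta+L_*/\Sigma).$$

Let $F^v$ be defined like $F$, with $A_\pm$ translated by $v$. Then $|F-F^v|\le C|v|/\Sigma$ and $\mathbb E[(F-F^v)\zeta_y]=I_y-I_{y-v}$. The $\zeta_y$ in one residue class modulo $2\kappa+1$ are orthogonal, so Bessel's inequality gives
$$\sum_y(I_y-I_{y-v})^2\le C|v|^2/\Sigma^2.$$
Averaging over $|v|\le L/2$ gives $\|I\|_2\le C(\eta+L_*/\Sigma)$. Since $\eta$ is arbitrary, $\|I\|_2\to0$.

If $z\in\gamma$ and $\nu(z)\le i$, then either $B_{i\kappa}(z)$ contains a slack vertex, or $z$ is among the last $(i+1)\kappa$ vertices of $\gamma$. By (2) and Lemma 3, for $i\ge1$,
$$\|q\|_2\le Ci^2\|I\|_2+Ci/\Sigma+Ce^{-ci}.$$
Let $\Sigma\to\infty$ and then $i\to\infty$. ∎

## 6. Proofs of the theorems

For two-valued weights, Corollary 9 verifies the influence criterion of Benjamini, Kalai and Schramm [18] for $F$. For general $G$, we combine a discretization with the martingale proof of their theorem, which is due to van Handel (see the discussion in [3]).

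**Proposition 10.** In the setting of Corollary 9, for fixed $\varepsilon\in(0,1]$, we have $\operatorname{Cov}(F(\omega),F(\omega^\varepsilon))\to0$ uniformly as $\Sigma\to\infty$.

*Proof.* The covariance equals $\sum_{S\ne\emptyset}(1-\varepsilon)^{|S|}\|F_S\|_2^2$, and $\operatorname{Var}F\le1$. So it suffices to show that $\sum_{0<|S|\le k}\|F_S\|_2^2\to0$ for each fixed $k$.

Fix $\lambda\in(0,1)$. Let $\hat\omega_e=\lfloor\omega_e/\lambda\rfloor$ and $\hat F=\mathbb E[F\mid\hat\omega]$. Let $Q_e$ be conditional expectation given $\hat\omega_e$ and all other weights. These projections commute with each other, with the Hoeffding projections and with $\mathbb E_*$.

Let $z(e)$ be an endpoint of $e$. Raising $\omega_e$ affects $T$ only if $e\in\gamma$, so
$$|F-Q_eF|\le C\lambda\,(\psi_{z(e)}+Q_e\psi_{z(e)}).$$
Since $\|\mathbb E_*g\|_2^2=\sum_Sp^{|S|}\|g_S\|_2^2$ for any $g$, Lemma 3 gives
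$$\sum_Sp^{|S|}\|F_S-\hat F_S\|_2^2\le\sum_e\|\mathbb E_*(F-Q_eF)\|_2^2\le C\lambda^2\|\psi\|_*^2\le C\lambda^2.\tag{24}$$

Let $d_e$ be the martingale differences of $\hat F$ in a fixed order of the edges. Then $\sum_e\|d_e\|_2^2\le1$. Also $\|d_e\|_1$ is at most the expected absolute change of $F$ when $\omega_e$ is resampled, which is at most $Cq_{z(e)}$.

The variables $\hat\omega_e$ take finitely many values. The dual form of the hypercontractive bound in Section 1, followed by Hölder's inequality, bounds the part of $d_e$ of degree at most $k$:
$$\|d_e^{\le k}\|_2^2\le C(k,\lambda)\|d_e\|_{4/3}^2\le C(k,\lambda)\|d_e\|_1\|d_e\|_2 .$$
Sum over $e$, apply Cauchy–Schwarz, and combine with (24):
$$\sum_{0<|S|\le k}\|F_S\|_2^2\le Cp^{-k}\lambda^2+C(k,\lambda)\|q\|_2 .$$
Let $\Sigma\to\infty$ and then $\lambda\to0$. ∎

**Proof of Theorem 1.** Take $D=\mathbb Z^2$, $A_+=\{0\}$ and $A_-=\{v\}$. The logistic function $\phi(t)=(1+e^{-(t-m)/\Sigma})^{-1}$ is $\Sigma$-admissible and has $\phi'\le1/\Sigma$.

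*Part 1.* We have $|\phi(T_v)-\mathbf 1\{T_v>m\}|\le e^{-|T_v-m|/\Sigma}$. By Lemma 4,
$$\|\phi(T_v)-\mathbf 1\{T_v>m\}\|_2^2\le C\Sigma\,\alpha(|v|-1).$$
Let $|v|\to\infty$ and then $\Sigma\to\infty$. Proposition 10 gives the claim for $m=m'$, uniformly in $m$. The form $(f,g)\mapsto\operatorname{Cov}(f(\omega),g(\omega^\varepsilon))$ is symmetric and positive semidefinite, so Cauchy–Schwarz gives the claim for all $m,m'$.

*Part 2.* By Lemma 4, $\Sigma:=\sqrt{\operatorname{Var}T_v}\to\infty$. Apply Proposition 10 to $\phi(t)=t/\Sigma$.

*Part 3.* Use the logistic function with $\Sigma=\Theta\sqrt{\log|v|}$. For $1\le i\le|v|$, the geodesic visits one of the $8i$ vertices with $|z|=i$. Hence
$$\|q\|_2^2\ge\sum_{i=1}^{|v|}\frac{(\mathbb E\phi'(T_v))^2}{8i}\ge\frac c{\Theta^2}\,\mathbb P(|T_v-m|\le\Sigma)^2 .$$
By Corollary 9, the left side tends to $0$ uniformly in $m$. Chebyshev's inequality gives the statement about the variance. ∎

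**Proof of Theorem 2.** Suppose that, for some $\Theta\ge1$, we have $\operatorname{Var}t(n,k)\le\Theta^2n/k$ along a sequence with $n\ge k\to\infty$. Let $D$ be the rectangle and let $A_\pm$ be its vertical sides. The function $\phi(t)=t\sqrt{k/n}/\Theta$ is $\Sigma$-admissible for every $\Sigma$, and $\sum_zq_z\ge\sqrt{nk}/\Theta$.

Fix $\eta$ and take $L\le L_*$ from Proposition 8. At most $CLn$ vertices of $D$ lie within $(C_0+1)L$ of its boundary. Since $\|q\|_2\le C$, they contribute at most $C\sqrt{L_*n}$ to $\sum_zq_z$. The other vertices contribute at most $\sum_{u\ L\text{-bulk}}\bar q^L_u\le C\eta\sqrt{nk}$. Therefore
$$1/\Theta\le C\eta+C\sqrt{L_*(\eta)/k}.$$
This is false when $\eta$ is small and then $k$ is large. ∎
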